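# Finite-time collapse and bounds on the collapse rate for a bubble in inviscid compressible liquid

Claude

*Autonomous unpublished manuscript*

## Abstract

We study Rayleigh's collapse problem for the compressible Euler equations with a free boundary. For every Tait exponent $\gamma>5$ we construct smooth solutions, at rest outside a ball, in which an empty spherical cavity collapses in finite time with $R(t)\sim (T-t)^\alpha$ and $\alpha>2/5$. This is the kind of collapse that Hunter predicted in 1960. His similarity flow has zero density at the wall, so it does not solve the liquid problem. We correct it to all orders through a thin layer and remove the remaining error by an energy estimate.

We also bound the speed of the wall for every entropy solution, with no smallness assumption, and with gas and surface tension allowed. For water ($\gamma=7$), every collapse satisfies $R(t)\lesssim (T-t)^{0.5543}$, while the constructed solutions have $\alpha<0.5585$. For a gas-filled bubble the same bound shows that the minimal radius is far larger than incompressible theory predicts when the gas content is small.

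## 1. Introduction

### 1.1. Equations governing the liquid-bubble system

Outside a spherical bubble of radius $R(t)$, the density $\rho$ and radial velocity $u$ of the liquid satisfy

$$
\partial_t\rho+r^{-2}\partial_r(r^2\rho u)=0,\qquad \partial_t(\rho u)+\partial_r(\rho u^2+p)+\frac{2\rho u^2}{r}=0,\qquad r>R(t). \tag{1.1}
$$

Here $p=\rho^\gamma/\gamma$ with $\gamma>1$, and $c=\rho^{(\gamma-1)/2}$ is the sound speed. By Tait's law the physical pressure is $p$ minus a constant, and $\gamma\approx7$ for water. We absorb this constant into the wall conditions

$$
\dot R=u,\qquad p=P(R):=P_0+\kappa R^{-3\gamma_0}-2\sigma R^{-1}\qquad\text{at } r=R(t). \tag{1.2}
$$

The constants $P_0,\kappa,\sigma$ are nonnegative: $\kappa$ measures the amount of gas and $\sigma$ is the surface tension. Zou [25] treats $P_0=0$, $\kappa,\sigma>0$, $\gamma_0>1$. The case $\kappa=\sigma=0$, $P_0>0$ is Rayleigh's problem for an empty or vapour-filled cavity. Throughout,

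$$
\ell=\frac2{\gamma-1},\qquad k_+=\frac{2}{(1+\sqrt\ell)^2},\qquad \alpha_+=\frac1{1+k_+},\qquad d_+=(\ell+2)k_+ .
$$

Large motions produce shocks, so we need weak solutions. Let $\langle\cdot\rangle$ be the average over $s\in(-1,1)$ with weight $(1-s^2)^{(\ell-1)/2}$. The weak entropy pairs of Lions, Perthame and Tadmor [18] are

$$
\eta_\psi=\rho\langle\psi(u+\ell cs)\rangle,\qquad q_\psi=\rho\langle(u+cs)\psi(u+\ell cs)\rangle .
$$

**Definition 1.1.** An *entropy solution* on $[0,T)$ consists of a positive, locally Lipschitz function $R$ with $P(R)>0$, and functions $\rho\ge0$, $u$ that are bounded for $t\le T'$, for each $T'<T$. We require that, for every convex $\psi\in C^1(\mathbb R)$,

$$
\partial_t\eta_\psi+\partial_rq_\psi\le-\frac{2\rho u}{r}\big\langle\psi(u+\ell cs)+cs\,\psi'(u+\ell cs)\big\rangle \tag{1.3}
$$

in distributions on $\{r>R(t)\}$. The initial data $(\rho_{in},u_{in})$ and the wall values (1.2) are attained as strong $L^1_{loc}$ traces.

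The choices $\psi(\xi)=\pm1,\pm\xi$ give (1.1). Classical solutions satisfy (1.3) with equality.

### 1.2. Observation from self-similar approximation

For an incompressible liquid, Rayleigh [22] found $R\simeq(T-t)^{2/5}$, with the kinetic energy concentrating at the origin. The wall speed is unbounded, so compressibility must eventually matter. Hunter [8] proposed that the final stage is described by

$$
u=-\frac{\alpha r}{\tau}\,w(x),\qquad c^2=\frac{\alpha^2r^2}{\tau^2}\,S(x),\qquad \tau=T-t,\quad x=\log\frac r{\tau^\alpha}, \tag{1.4}
$$

with $w(0)=1$ and $S(0)=0$. The exponent is selected by smoothness at a sonic point. We write $\alpha=1/\lambda$ and $\lambda=1+k$, so that $|\dot R|\simeq R^{-k}$.

The flow (1.4) ends at a vacuum and violates (1.2). Near its front $c^2\simeq\tau^{\alpha-2}(r-\tau^\alpha)$, so the true wall density is reached at a distance of order $\tau^{2-\alpha}$. Inside this layer the liquid is not a small relative perturbation of the profile. The type of the boundary also changes: it is degenerate for the profile and noncharacteristic for the liquid. Thus the existence of a profile does not by itself show that a cavity in a liquid can collapse.

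### 1.3. Review on previous results regarding bubble collapse

Near equilibrium, Shapiro and Weinstein [23] proved radiative decay for the linearized problem. Zou [25] proved almost global existence and decay for small spherical solutions of (1.1)–(1.2). These results do not reach the violent motions responsible for cavitation damage and sonoluminescence.

Hunter [8] computed $\alpha\approx0.5552$ for $\gamma=7$. The similarity equations were studied further by Brushlinskii and Kazhdan [2] and by Lazarus [15]. Formal corrections for the finite wall density appear in [1, 7], and simulations of the full problem in [6, 14].

The rigorous work we know concerns other settings. Jenssen and Tsikkou [10] study similarity flows into a vacuum for the non-isentropic system, and Kim [12] constructs smooth profiles whose density vanishes on a sphere. Smooth implosions without a boundary were constructed by Merle, Raphaël, Rodnianski and Szeftel [21]. Converging shocks are treated in [3, 9]. For incompressible liquids, Luo and Yang [19] construct cavities that collapse onto a circle with concentration of energy. To our knowledge, no collapsing solution of (1.1)–(1.2) with positive wall density has been constructed before.

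### 1.4. Statement of the main results

**Theorem 1.2 (Collapse of an empty cavity).** *Let $\gamma>5$, $\kappa=\sigma=0$, $P_0>0$ and $\rho_\infty>0$. There is an exponent $\alpha=1/(1+k)$, depending only on $\gamma$, with*

$$
\alpha_+\le\alpha<1,\qquad \alpha>\frac{2\gamma}{5\gamma-3}>\frac25,
$$

*and a solution of (1.1)–(1.2) on a finite interval $[0,T)$ with the following properties.*

*(i) It is $C^\infty$ up to the wall, $\rho>0$, and $(\rho,u)=(\rho_\infty,0)$ for large $r$.*

*(ii) As $\tau=T-t\to0$,*

$$
R=\tau^\alpha\big(1+O(\tau^{1-\alpha})\big),\qquad \dot R=-\alpha\tau^{\alpha-1}\big(1+O(\tau^{1-\alpha})\big).
$$

*(iii) With the profile $(w,S)$ of Proposition 3.1, uniformly for $R(t)\le r\le1$,*

$$
u=-\frac{\alpha r}\tau w(x)+O(1),\qquad c^2=\frac{\alpha^2r^2}{\tau^2}S(x)+O(r^{-k}).
$$

*In particular $\sup_r p\simeq\tau^{-(\ell+2)(1-\alpha)}$, although $p=P_0$ at the wall.*

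*(iv) The solution extends smoothly to $t=T$ for $r>0$. The energy in $\{r\le\varepsilon\}$ tends to $0$ as $\varepsilon\to0$, uniformly in $t$.*

*For $\gamma=7$ one can take $0.5543<\alpha<0.5585$.*

**Theorem 1.3 (Bound for all entropy solutions).** *Let $\gamma>1$, and consider any entropy solution with $\ell c_{in}-u_{in}\le Z_0$, where $Z_0>0$. Then*

$$
\ell c-u\le2Z_0\max\Big\{1,\Big(\frac{Z_0t}{\ell r}\Big)^{k_+}\Big\} \tag{1.5}
$$

*almost everywhere on $\{\rho>0\}$, and for almost every $t$ on the wall.*

**Corollary 1.4.** *(i) If $R(t)\to0$ as $t\to T<\infty$, then $R(t)\lesssim(T-t)^{\alpha_+}$ near $T$.*

*(ii) Suppose $3\gamma_0>d_+$, $0<\kappa\le1$, $R(0)\ge1$ and $T<\infty$. Then on $[0,T)$,*

$$
R(t)\ge C^{-1}\kappa^{\frac1{3\gamma_0-d_+}},\qquad P(R(t))\le P_0+C\kappa^{-\frac{d_+}{3\gamma_0-d_+}},
$$

*where $C$ depends only on $\gamma,\gamma_0,\sigma,Z_0,T$.*

### 1.5. Comments on the results

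1. *The fastest collapse.* We have $\alpha_+>2/5$ for $\gamma\le84$, so Rayleigh's law is then impossible, even with shocks. For $\gamma=7$, $\alpha_+=0.55437\ldots$. The two theorems therefore place the smallest possible collapse exponent between $0.5543$ and $0.5585$. Hunter's numerical value lies in this interval.

2. *The gas cushion.* Incompressible energy balance gives a minimal radius of order $\kappa^{1/(3\gamma_0-3)}$. For air in water ($\gamma_0=1.4$, $\gamma=7$) this is about $\kappa^{0.83}$, with peak wall pressure $\kappa^{-2.5}$. Corollary 1.4 gives $R\gtrsim\kappa^{0.431}$ and wall pressure $O(\kappa^{-0.81})$.

3. *What is not proved.* The data in Theorem 1.2 are specially prepared. We do not prove that the collapse is stable, or that a liquid initially at rest follows it. We also do not prove that $\alpha$ is unique or that Corollary 1.4(ii) is sharp.

4. *Borrowed ideas.* The weight $r^{k_+}$ appears in Tsuge's invariant regions for flow outside a fixed ball [24]. The profile is an auxiliary object for which we claim no priority. We include a short proof of the properties we need, by shooting and barriers in the spirit of [9, 21]. The shifted coordinate of Section 4 follows Lighthill's method of strained coordinates [17]. Correcting a high-order approximation backwards from the singular time is a strategy used in [13, 20].

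### 1.6. Strategy of the proof

1. *The general bound.* For the exponent $k_+$, the geometric source of the weighted incoming Riemann invariant is minus a perfect square. The same identity works inside the entropy integrals, and the flux at the wall has the right sign.

2. *The layer.* In the self-similar mass variable $y$, the pressure near the wall is proportional to $y+\theta$, where $\theta$ is a positive power of $\tau$. We evaluate the profile at $z=y+\theta$. A single expansion is then valid both in the layer and outside it.

3. *The corrections.* Each correction solves an ODE with singular points at the vacuum and at the sonic point. Its singular solution at the vacuum adjusts the wall pressure. Resonances produce only powers of $\log\theta$.

4. *The remainder.* Coefficients in the layer are much larger than $1/\tau$, but their logarithmic derivatives along particle paths are $O(1/\tau)$. In the Lagrangian volume variable, the energy estimate sees only these derivatives at top order. It loses a power of $\tau$, which the accuracy of the approximation absorbs.

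### 1.7. Organization of the sections

Section 2 proves Theorem 1.3 and its corollary. Section 3 constructs the profile. Sections 4 and 5 build the approximate solution, and Section 6 removes its error. Section 7 extends the solution to the whole liquid.

## 2. The bound for entropy solutions

*Proof of Theorem 1.3.* In this section $k=k_+$. Since $2/k=(1+\sqrt\ell)^2$,

$$
2uX-k(u+X)(u+\ell X)=-k(u-\sqrt\ell X)^2\qquad(u,X\in\mathbb R). \tag{2.1}
$$

Fix $t_1\in(0,T)$, put $L=Z_0t_1/\ell$, and define on $[0,t_1]$

$$
H(t)=\frac{Z_0}{1-t/(2t_1)},\qquad h(t,r)=H(t)\max\{1,(L/r)^k\}.
$$

Then $H'=H^2/(2\ell L)$ and $Z_0\le H\le2Z_0$. Set

$$
X=cs,\quad a=-u-\ell X-h,\quad \Psi(a)=a_+^4,\quad \eta=\rho\langle\Psi\rangle,\quad q=\rho\langle(u+X)\Psi\rangle .
$$

Apply (1.3) with $\psi(\xi)=(\xi_0-\xi)_+^2$, multiply by the nonnegative Lipschitz function $12(-h-\xi_0)_+$, and integrate in $\xi_0$. This gives

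$$
\partial_t\eta+\partial_rq\le\rho\Big\langle\Psi'(a)\Big[\frac{2uX}r-h_t-(u+X)h_r\Big]-\frac{2u}r\Psi(a)\Big\rangle .
$$

For $r<L$ we have $h_t\ge0$, $h_r=-kh/r$ and $h=-(u+\ell X)-a$. By (2.1), the square bracket is at most $-ka(u+X)/r$.

For $r>L$ we have $h_r=0$, $h_t=h^2/(2\ell L)$ and

$$
2uX=-2hX-2\ell X^2-2aX\le \frac{h^2}{2\ell}-2aX .
$$

So the bracket is at most $-2aX/r$.

Since $a\Psi'=4\Psi$, we obtain $\partial_t\eta+\partial_rq\le C\eta$ and $|q|\le C\eta$. Here $C$ depends on the bounds of the solution on $[0,t_1]$. At the wall,

$$
q-\dot R\eta=\rho c\,\langle s\,\Psi(-u-\ell cs-h)\rangle\le0,
$$

because the weight is even and $s\mapsto\Psi(-u-\ell cs-h)$ is nonincreasing. Hence

$$
\frac d{dt}\int_R^\infty\eta e^{-r}\,dr\le C\int_R^\infty\eta e^{-r}\,dr .
$$

Initially $\eta=0$, so $\eta=0$ for $t\le t_1$. This means $\ell c-u\le h$ where $\rho>0$, and the inequality passes to the wall trace. Taking rational $t_1\downarrow t$ proves (1.5). ∎

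*Proof of Corollary 1.4.* For almost every $t$ with $R\le1$, (1.5) gives $\ell c-\dot R\le CR^{-k}$ at the wall. Thus $-\frac d{dt}R^{1+k}\le C$, and integration up to $T$ proves (i).

If also $\dot R\le0$, then $P(R)=c^{\ell+2}/\gamma\le CR^{-d_+}$. The inequality $(\sqrt\ell-2)^2\ge0$ shows that $d_+\ge4/3$. The surface tension can therefore be absorbed, and $\kappa R^{-3\gamma_0}\le C'R^{-d_+}$ with $C'\ge1$. So $\dot R>0$ almost everywhere on the set where $R<(\kappa/C')^{1/(3\gamma_0-d_+)}$, and $R$ cannot enter that range. This proves (ii). ∎

## 3. The self-similar profile

From now on $\gamma>5$, that is, $\ell<1/2$. Put

$$
v=1-w,\qquad D=S-v^2,\qquad M=3w-\ell k,\qquad Q=k(w+\ell v)-2wv .
$$

Substituting (1.4) into (1.1) gives

$$
w'=-M+\ell vJ,\qquad S'=2S(J-1),\qquad \ell DJ=Q, \tag{3.1}
$$

where $'=d/dx$ and the second equation defines $J$.

**Proposition 3.1.** *There are $k\in(0,k_+]$ with $k<3/(\ell+2)$, and functions $w,S$ analytic in a neighbourhood of $[0,\infty)$ that solve (3.1) for $x>0$, such that:*

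*(i) $w(0)=1$, $S(0)=0$, $S'(0)>0$, and $w<1$, $S>0$ for $x>0$;*

*(ii) $D$ has a simple zero $x_*>0$, with $D>0$ on $(0,x_*)$ and $D<0$ on $(x_*,\infty)$;*

*(iii) $e^{\lambda x}(w,\sqrt S)$ has a finite limit as $x\to\infty$, with positive second component.*

*For $\gamma=7$ one can take $0.7906<k<0.8038$.*

### 3.1. The curve through the sonic point

Multiplying (3.1) by $D$ gives the polynomial vector field

$$
\dot w=-G,\qquad \dot S=2S(Q/\ell-D),\qquad G:=MD-vQ. \tag{3.2}
$$

We use the sonic value $w_*=1-v_*\in(0,1)$ as the parameter and set

$$
k=\frac{2w_*v_*}{w_*+\ell v_*},\qquad \tilde w=1-\tilde v=\frac{\ell v_*}{w_*+\ell v_*},\qquad w^\sharp=\max\{w_*,\tilde w\}.
$$

Then $Q=2(w-w_*)(w-\tilde w)$, and $(w_*,v_*^2)$ is a zero of (3.2). By Cauchy–Schwarz, $k\le k_+$. From $\ell k=2w_*\tilde w$ and $w_*\tilde w=\ell v_*\tilde v$ we get

$$
M>w\quad\text{for }w\ge w_*,\qquad w\ge\sqrt\ell\,v>\ell v\quad\text{for }w^\sharp\le w<1. \tag{3.3}
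$$

The quantity $w_*-\tilde w-\ell v_*$ increases with $w_*$. Let $w_2$ be its zero, and restrict to $0<w_*<w_2$.

In the rest of this subsection all coefficients are evaluated at the sonic point, where $Q_w=2(w_*-\tilde w)<2\ell v$. Define

$$
F(j)=2\ell(1+\ell)j^2-\ell(2v+2M+Q_w)j+Q_wM,\qquad \nu(j)=2v\big[(1+\ell)j-v-M\big].
$$

Then $F(0)=Q_wM$ and $F(v)=(Q_w-2\ell v)(M-\ell v)$. So $F$ has real roots $j_-<j_+$, with

- $j_-<0<j_+$ if $w_*<\tilde w$;
- $0\le j_-<v<j_+$ if $w_*\ge\tilde w$.

In both cases $\ell j_--M<0$ and $\nu(j_-)<0$.

In the coordinates $(w,D)$, the linearization of (3.2) has eigenvalues $\nu(j_-)<\nu(j_+)$. The first has eigenvector $(\ell j_--M,\nu(j_-))$. Let $\Gamma$ be the corresponding strong stable manifold. It is analytic, depends continuously on $w_*$, and is transversal to $\{D=0\}$. Thus $J=Q/(\ell D)$ is analytic along $\Gamma$, with $vJ=j_-$ at the sonic point. So $\Gamma$ gives an analytic local solution of (3.1), with $w'<0$, $S'<0$ and $D'<0$.

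### 3.2. Shooting to the vacuum

Follow $\Gamma$ into $w>w_*$ for as long as $G>0$. There it is a graph with

$$
\frac{dS}{dw}=\frac{2S(D-Q/\ell)}G .
$$

The right side is $O(S)$ for large $S$, so $S$ cannot blow up.

On $(w_*,w^\sharp]$ we have $Q\le0$, so $S$ and $D$ increase and $G>0$. For $w^\sharp<w<1$ we have $Q>0$, so $G\ge0$ forces $D>0$. At a zero of $G$ in this range, $\dot S=2SD(M/(\ell v)-1)>0$ by (3.3), and $\Gamma$ crosses $\{G=0\}$ transversally. Exactly one of the following therefore occurs:

- (U) the graph reaches $w=1$ with $S>0$;
- (L) it meets $\{G=0\}$ at some $w<1$;
- (V) it tends to $(w,S)=(1,0)$.

Conditions (U) and (L) are open in $w_*$. By connectedness, (V) occurs in any closed parameter interval on which (L) fails at one end and (U) fails at the other.

**Small $w_*$.** The convex function $S_0(w)=v^2+Q/\ell$ equals $v_*^2$ at $w_*$ and $k/\ell$ at $1$. For small $w_*$ we have $k/\ell<v_*^2$, so $S_0<v_*^2$ on $(w_*,1]$. While $S\ge v_*^2$ we then have $D>\max\{0,Q/\ell\}$. By (3.3), $G>0$, and $S$ keeps increasing. Hence (U) holds.

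**A barrier.** Let $w_*>\tilde w$, and put

$$
\zeta=w-w_*,\qquad \tilde\zeta=w-\tilde w,\qquad n=\frac{3-\ell k}{(\ell+2)\tilde v},\qquad D_b=\frac{2v\zeta}{\ell n}.
$$

Where $D=D_b$, we have $vJ=n\tilde\zeta$. Using $(\ell+2)n\tilde\zeta-M=v(3-(\ell+2)n)$, we find there

$$
\frac{\ell n}2(D-D_b)'=(\ell nv+2\zeta)(n\tilde\zeta-v)+(\ell nv-v+\zeta)(\ell n\tilde\zeta-M)=-v\Lambda(w), \tag{3.4}
$$

where

$$
\Lambda=(\ell n-1)M+\ell n\tilde v-\ell(1+\ell)n^2\tilde\zeta+\big((\ell+2)n-1\big)\zeta .
$$

The function $\Lambda$ is affine in $w$. With $\tilde\zeta_*=w_*-\tilde w$, its end values are given by

$$
2\tilde\zeta_*\Lambda(w_*)=-F(n\tilde\zeta_*),\qquad \Lambda(1)=n\tilde v(\ell n-2)+\big((\ell+2)n-1\big)v_* .
$$

Along $\Gamma$, $D/D_b\to n\tilde\zeta_*/j_-$ as $w\downarrow w_*$. Since $w'<0$, (3.4) has two consequences.

(a) Suppose $\Lambda(w_*)<0$, $\Lambda(1)<0$ and $n\tilde\zeta_*<v_*$. Then $n\tilde\zeta_*<j_-$, so $D<D_b$ initially, and this persists. As $D_b(1)=0$, (U) fails.

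(b) Suppose $\Lambda(w_*)>0$, $\Lambda(1)>0$, and $M>\ell n\tilde\zeta$ on $[w_*,1]$. Then $j_-<n\tilde\zeta_*$, so $D>D_b$ throughout. Hence $G=D(M-\ell vJ)>0$, and (L) fails.

**$w_*$ close to $w_2$.** Define $b>1$ by $b^2-b-1=1/\ell$, and put $N=(1+\ell)n$. At $w_*=w_2$,

$$
w_*=\ell bv_*,\qquad \tilde w=\frac1{b+1},\qquad \tilde\zeta_*=\ell v_*,\qquad \tilde v=(1+\ell)v_* .
$$

Substitution gives

$$
N=\frac{3(b^2-1)-2b/(b+1)}{2b^2-2b-1},\qquad b-N=\frac{(b^2-b-3)(2b^2-b-1)}{(b+1)(2b^2-2b-1)} .
$$

Since $\ell<1/2$, we have $b^2-b>3$, and so $0<N<b$. It follows that $\ell n=N/(b(b-1))<1$, which gives $n\tilde\zeta_*<v_*$. Also $\ell n\tilde v=\ell Nv_*<w_*<M(w_*)$. Therefore

$$
\Lambda(w_*)=(\ell n-1)\big(M(w_*)-\ell n\tilde v\big)<0,\qquad \Lambda(1)=v_*\Big(\frac{N(N-1)}{b(b-1)}-1\Big)<0 .
$$

These strict inequalities persist for $w_*$ slightly below $w_2$, so (a) applies. Thus (V) occurs for some $w_*$.

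**The case $\gamma=7$.** Here $w_2>0.46$. The formulas above give these rounded values of rational numbers.

| $w_*$ | $k$ | $\tilde\zeta_*$ | $n$ | $\Lambda(w_*)$ | $\Lambda(1)$ |
|---|---|---|---|---|---|
| 0.37 | 0.80379 | 0.0079 | 1.8354 | 0.052 | 0.443 |
| 0.43 | 0.79065 | 0.1235 | 1.6910 | −0.214 | −0.0055 |

So (b) applies at $0.37$ and (a) applies at $0.43$. Since $k$ decreases on this interval, we obtain the stated range.

### 3.3. The two ends

The point $(1,0)$ is a saddle of (3.2), with eigenvalues $-k$ and $2k/\ell$. In case (V), $\Gamma$ lies on its unstable manifold. This is an analytic curve

$$
S=\frac{k(\ell+2)}{\ell(3-\ell k)}\,v+O(v^2).
$$

Along it $dx/dv=D/G$ is analytic and positive at $v=0$. Translating $x$ gives (i).

Beyond the sonic point, the solution enters the quadrant $\{w<w_*,\ 0<S<v_*^2\}$. Because $w_*<w_2$, we have $S_0'(w_*)<0$, and so $S_0>v_*^2$ for $w<w_*$. In the quadrant this gives $D<\min\{0,Q/\ell\}$. Hence $J<1$, and $S$ decreases. On $w=w_*$ we have $w'=-M<0$, and for very negative $w$ we have $w'=-w+O(1)>0$. The solution thus stays in a bounded part of the quadrant, away from $D=0$. This proves (ii).

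Since $S$ is monotone, its limit set lies in $\{S'=0\}$, so $S\to0$. On $S=0$ the equation is $w'=-w(k+v)/v$, so $w\to0$. Near the origin,

$$
w'=-\lambda w+O(w^2+S),\qquad (\sqrt S)'=\sqrt S\,\big(-\lambda+O(|w|+S)\big),
$$

which gives (iii).

Finally, let $e=\rho u^2/2+p/(\gamma-1)$. The energy of (1.4) in $0<x<x_1$ is a positive multiple of $\tau^{\alpha(3-k(\ell+2))}$. Its $t$-derivative is $-\alpha r^3\tau^{-1}(ve-wp)$, evaluated at $x_1$. This is negative for large $x_1$, because $w\to0$ and $p\le(\gamma-1)e$. Hence $k<3/(\ell+2)$, and Proposition 3.1 is proved. ∎

## 4. The shifted Lagrangian problem

### 4.1. Change of variables

From now on $\kappa=\sigma=0$. In the mass coordinate $m=\int_R^r\rho s^2\,ds$, the problem is

$$
r_{tt}+r^2\partial_mp=0,\qquad p=\gamma^{-1}(r^2r_m)^{-\gamma},\qquad p|_{m=0}=P_0 .
$$

Define

$$
\beta=3\alpha-\ell(1-\alpha),\qquad \mu=(\ell+2)(1-\alpha),\qquad \delta=1-\frac1\gamma,\qquad g=\alpha(1-\alpha),
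$$

$$
y=m\tau^{-\beta},\qquad \theta=P_0\tau^\mu/g,\qquad z=y+\theta,\qquad r=\tau^\alpha\Phi(\theta,z).
$$

The operator $\tau\partial_\tau$ at fixed $m$ becomes

$$
\mathcal D=\mathcal D_0+(\mu+\beta)\theta\partial_z,\qquad \mathcal D_0=\mu\theta\partial_\theta-\beta z\partial_z .
$$

Let $\mathcal T=(\mathcal D+\alpha)(\mathcal D+\alpha-1)$, and define $\mathcal T_0$ in the same way from $\mathcal D_0$. With $\Pi(\Phi)=\gamma^{-1}(\Phi^2\Phi_z)^{-\gamma}$, we must solve

$$
\Phi^{-2}\mathcal T\Phi+\partial_z\Pi(\Phi)=0\quad(z>\theta),\qquad \Pi(\Phi)=g\theta\quad(z=\theta). \tag{4.1}
$$

The profile gives a function $\Phi_0(z)=e^x$ through

$$
z=\int_0^x\big(\alpha e^{x'}\sqrt{S(x')}\big)^\ell e^{3x'}\,dx' .
$$

With $\Pi_0=\Pi(\Phi_0)$, it satisfies $\Phi_0^{-2}\mathcal T_0\Phi_0+\Pi_0'=0$.

By Proposition 3.1(i), $z^\delta$ is an analytic coordinate near $x=0$. Therefore $\Phi_0$, $z^{1-\delta}\Phi_0'$ and $\Pi_0/z$ are positive analytic functions of $z^\delta$ near $0$. Also $\Phi_0(0)=1$, and the equation gives $\Pi_0'(0)=g$.

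Let $z_*$ correspond to $x_*$, and fix $z_1=z_*+5$. The linearizations of the pressure and of the equation, with $\mathcal T_0$ in place of $\mathcal T$, are

$$
\pi[f]=-\gamma\Pi_0\Big(\frac{2f}{\Phi_0}+\frac{f_z}{\Phi_0'}\Big),\qquad Lf=\Phi_0^{-2}\mathcal T_0f+\frac{2\Pi_0'}{\Phi_0}f+\partial_z\pi[f].
$$

### 4.2. The linear ODE

For $a\in\mathbb C$, put $\omega=\mu a+\alpha$. Then $L(\theta^af(z))=\theta^aL_af$, where $L_a=A_2\partial_z^2+A_1\partial_z+A_0$ and

$$
\begin{aligned}
A_2&=\frac{\beta^2z^2}{\Phi_0^2}-\frac{\gamma\Pi_0}{\Phi_0'}=-\frac{\gamma\Pi_0}{\Phi_0'}\,\frac DS,\\
A_1&=\frac{\beta(\beta+1-2\omega)z}{\Phi_0^2}-\Big(\frac{\gamma\Pi_0}{\Phi_0'}\Big)'-\frac{2\gamma\Pi_0}{\Phi_0},\\
A_0&=\frac{\omega(\omega-1)}{\Phi_0^2}+\frac{2\Pi_0'}{\Phi_0}-2\gamma\Big(\frac{\Pi_0}{\Phi_0}\Big)' .
\end{aligned}
$$

The second formula for $A_2$ follows by comparing the mass flux through $x=\mathrm{const}$, namely $\beta m/\tau=\alpha\rho r^3v/\tau$, with the Lagrangian sound speed $\rho cr^2$.

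Let $\mathcal P$ be the algebra of analytic functions on $(0,z_1]$ that have an asymptotic expansion

$$
\sum_j c_jz^{b_j}(\log z)^{i_j}\quad\text{at }0,\qquad b_j\to\infty,\quad i_j\in\mathbb N_0,
$$

which may be differentiated term by term. It is closed under differentiation and integration.

**Lemma 4.1.** *Let $e\in\mathcal P$ with $e=O(z^{-n})$, where $n>0$ and $n\notin\{\delta,1\}$. There are solutions of $L_af=e$ and $L_af^h=0$ on $(0,z_1]$, meromorphic in $a\in\mathbb C$, whose Laurent coefficients belong to $\mathcal P$. Coefficient by coefficient,*

$$
f,\ z^{1-\delta}f'=O(z^{-n}),\qquad f^h,\ z^{1-\delta}(f^h)'=O(z^{-1}),\qquad \pi[f^h]-1=O(z^\delta).
$$

*Proof.* **Step 1: the vacuum.** Near $0$,

$$
z^\delta L_a=-a_2\big[(z\partial_z)^2+(1-\delta)z\partial_z\big]+O(z^\delta),\qquad a_2>0,
$$

with coefficients analytic in $z^\delta$ and polynomial in $a$. In the variable $z^\delta$ the indicial roots are $0$ and $-\ell/2\notin\mathbb Z$. Frobenius theory [4] gives homogeneous solutions $f_0,f_1$ on $(0,z_*)$, entire in $a$, such that $f_0$ and $z^{1-\delta}f_1$ are analytic in $z^\delta$. We normalize them by $f_0(0)=1$ and $\pi[f_1](0)=1$.

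The function $W=A_2(f_0f_1'-f_0'f_1)$ is analytic in $z^\delta$ and does not vanish on $[0,z_*)$. Set

$$
f^\flat=f_1\int_{z'}^z\frac{f_0e}W-f_0\int_{z_*/2}^z\frac{f_1e}W,
$$

where $z'=0$ if $n<1$ and $z'=z_*/2$ if $n>1$. The two integrals are $O(z^{1-n})$ and $O(1+z^{\delta-n})$. So $L_af^\flat=e$, and $f^\flat$ and $z^{1-\delta}(f^\flat)'$ are $O(z^{-n})$. These bounds and the expansion of $f^\flat$ at $0$ hold locally uniformly in $a$.

**Step 2: the sonic point.** The coefficient $A_2$ has a simple zero at $z_*$. The power series recursion there has denominators

$$
(j+1)\big(A_1(z_*;a)+jA_2'(z_*)\big),\qquad j\ge0 .
$$

These are nonconstant affine functions of $a$, with a discrete set of zeros. By the Frobenius convergence theorem, there are solutions of $L_af_2=0$ and $L_af_e=e$ that are analytic at $z_*$ and meromorphic in $a$, with $f_2(z_*)=1$ and $f_e(z_*)=0$. They extend to $(0,z_1]$, because $A_2$ has no other zero there. On $(0,z_*)$, write

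$$
f_2=c_0f_0+c_1f_1,\qquad f_e=f^\flat+d_0f_0+d_1f_1,
$$

with coefficients meromorphic in $a$.

**Step 3: $c_1\not\equiv0$.** Take $a$ real, very negative, and not a pole. Then $A_0>0$ on $[0,z_*]$ and $A_1(z_*)>0$. If $c_1(a)=0$, then $f_0$ is analytic at $z_*$.

Near $0$ we have $f_0=1+A_0(0)z^\delta/(a_2\delta)+\cdots$, so $f_0'>0$. At a first zero of $f_0'$ in $(0,z_*)$ we would have $f_0''=-A_0f_0/A_2>0$, which is impossible. Hence $f_0(z_*)>0$ and $f_0'(z_*)\ge0$. This contradicts the equation at $z_*$, which reads $A_1f_0'+A_0f_0=0$.

Now take $f^h=f_2/c_1$ and $f=f_e-d_1f^h$. Near $0$, these differ from $f_1$ and $f^\flat$ by meromorphic multiples of $f_0$. Since $\pi[f_0]=O(z)$, all the assertions follow. ∎

## 5. The approximate solution

We work on $\theta\le z\le z_1$ with $\theta$ small. Write $h=O_b(\theta^q)$ if $(\theta\partial_\theta)^i(z\partial_z)^jh=O(\theta^q)$ for all $i,j$.

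A *term of order greater than $q$* is a function

$$
\theta^a(\log\theta)^ie(z),\qquad e\in\mathcal P,\quad e=O(z^{-n}),\quad n\ge0,\quad a-n>q .
$$

Since $z\ge\theta$, such a term is $O_b(\theta^q)$. We may always increase $n$ slightly.

Let $\mathcal A_q$ consist of the functions $h$ for which there are numbers $q\le q_1\le q_2\le\cdots\to\infty$ and terms $h_j$ of order greater than $q_j$ such that

$$
h-\sum_{j<J}h_j=O_b(\theta^{q_J})\qquad\text{for every }J .
$$

Let $\mathcal B_q$ be the corresponding class of functions of $\theta$ alone, built from terms $\theta^a(\log\theta)^i$ with $a>q$. Put

$$
\mathcal X_q=\{f\in\mathcal A_q:\ z^{1-\delta}f_z\in\mathcal A_q\},\qquad \vartheta=\delta/2 .
$$

The following rules come directly from the definitions.

1. $\mathcal A_q\mathcal A_{q'}\subset\mathcal A_{q+q'}$. By Taylor's formula, $(1+h)^s-1-sh\in\mathcal A_{2q}$ for $h\in\mathcal A_q$ and $q>0$.
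2. $\mathcal A_q$ is preserved by $\theta\partial_\theta$ and $z\partial_z$, and by multiplication by $\theta/z$ or by a bounded element of $\mathcal P$. In particular $\mathcal D$ preserves $\mathcal A_q$, and $\mathcal D_0$ preserves $\mathcal X_q$.
3. Multiplication by $\theta z^{\delta-1}$ maps $\mathcal A_q$ into $\mathcal A_{q+\delta}$.
4. Restriction to $z=\theta$ maps $\mathcal A_q$ into $\mathcal B_q$.
5. Modulo $\mathcal A_{q+\vartheta}$, each element of $\mathcal A_q$ is a finite sum of terms of order greater than $q$. The same holds for $\mathcal B_q$.

Define the interior and boundary errors of $\Phi=\Phi_0+f$ by

$$
E(f)=\Phi^{-2}\mathcal T\Phi+\partial_z\Pi(\Phi),\qquad B(f)=\frac{\Pi(\Phi)|_{z=\theta}}{g\theta}-1 .
$$

The linear part of $B$ is $B'f=\pi[f]|_{z=\theta}/(g\theta)$.

**Lemma 5.1.** *We have $E(0)\in\mathcal A_\vartheta$ and $B(0)\in\mathcal B_\vartheta$. If $f\in\mathcal X_\vartheta$ and $\tilde f\in\mathcal X_q$ with $q\ge\vartheta$, then*

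$$
E(f+\tilde f)-E(f)-L\tilde f\in\mathcal A_{q+\vartheta},\qquad B(f+\tilde f)-B(f)-B'\tilde f\in\mathcal B_{q+\vartheta}.
$$

*Proof.* The key identity is

$$
\mathcal D-\mathcal D_0=(\mu+\beta)\,\theta z^{\delta-1}\cdot z^{1-\delta}\partial_z .
$$

Together with $\mathcal D^2-\mathcal D_0^2=\mathcal D(\mathcal D-\mathcal D_0)+(\mathcal D-\mathcal D_0)\mathcal D_0$, it shows that $\mathcal T-\mathcal T_0$ maps $\mathcal X_q$ into $\mathcal A_{q+\delta}$. It also shows that $(\mathcal T-\mathcal T_0)\Phi_0\in\mathcal A_\vartheta$, whence $E(0)\in\mathcal A_\vartheta$. The claim about $B(0)$ follows from $\Pi_0(\theta)=g\theta(1+O(\theta^\delta))$.

For $\Phi=\Phi_0+f$ we have $\mathcal T\Phi+\Phi_0^2\Pi_0'\in\mathcal A_\vartheta$. Thus the increment of $\Phi^{-2}\mathcal T\Phi$ equals $\Phi_0^{-2}\mathcal T_0\tilde f+2\Pi_0'\tilde f/\Phi_0$ modulo $\mathcal A_{q+\vartheta}$. Finally,

$$
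\Pi(\Phi_0+f)=\Pi_0\,(1+f/\Phi_0)^{-2\gamma}(1+f_z/\Phi_0')^{-\gamma}.
$$

So the increment of $\Pi$ equals $\pi[\tilde f]$ modulo $z\mathcal A_{q+\vartheta}$. Differentiating this in $z$, and restricting it to $z=\theta$, gives the two assertions. ∎

**Lemma 5.2.** *Given $E\in\mathcal A_q$ and $B\in\mathcal B_q$, there is $\tilde f\in\mathcal X_q$ with $L\tilde f+E\in\mathcal A_{q+\vartheta}$ and $B'\tilde f+B\in\mathcal B_{q+\vartheta}$.*

*Proof.* By rule 5 it is enough to treat finitely many terms. For an interior term $\theta^a(\log\theta)^ie(z)$, take $f$ from Lemma 4.1 and form

$$
f^{\mathrm{int}}=i!\operatorname*{Res}_{a'=a}\frac{\theta^{a'}f(z;a')}{(a'-a)^{i+1}} .
$$

Then $Lf^{\mathrm{int}}=\theta^a(\log\theta)^ie$. The residue is a finite sum of products of $\theta^a(\log\theta)^j$ with Laurent coefficients of $f$, so $f^{\mathrm{int}}\in\mathcal X_q$. Its boundary contribution lies in $\mathcal B_q$, and we absorb it into $B$.

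For a boundary term $\theta^a(\log\theta)^i$ with $a>q$, use

$$
f^{\mathrm{bd}}=g\,i!\operatorname*{Res}_{a'=a+1}\frac{\theta^{a'}f^h(z;a')}{(a'-a-1)^{i+1}} .
$$

Then $Lf^{\mathrm{bd}}=0$, and $f^{\mathrm{bd}}\in\mathcal X_q$ by the choice $n=1$. Since $\pi[f^h]=1+O(z^\delta)$,

$$
B'f^{\mathrm{bd}}-\theta^a(\log\theta)^i\in\mathcal B_{q+\delta}.
$$

A linear combination of these functions is the required $\tilde f$. ∎

**Proposition 5.3.** *There is a smooth $f$ such that $f$ and $z^{1-\delta}f_z$ are $O_b(\theta^\vartheta)$, while $E(f)$ and $B(f)$ are $O_b(\theta^N)$ for every $N$.*

*Proof.* The two lemmas give, inductively, $f^{(j)}\in\mathcal X_{j\vartheta}$ such that the errors of $\sum_{j\le J}f^{(j)}$ are $O_b(\theta^{(J+1)\vartheta})$.

Let $\chi$ be a cutoff equal to $1$ near $0$, and put $f=\sum_j\chi(\theta/\theta_j)f^{(j)}$. If $\theta_j\to0$ fast enough, as in Borel's lemma, then $f-\sum_{j\le J}f^{(j)}$ and its image under $z^{1-\delta}\partial_z$ are $O_b(\theta^{J\vartheta})$ for every $J$. The formulas in the proof of Lemma 5.1 then show that $E(f)$ and $B(f)$ are $O_b(\theta^{J\vartheta})$ for every $J$. ∎

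## 6. Energy estimate and removal of the error

Use the volume $V=r^3/3$ as the unknown and $\tau$ as time. With $I(V)=(3V)^{-4/3}$ and $p(V_m)=V_m^{-\gamma}/\gamma$, the problem becomes

$$
\mathcal K(V):=I(V)V_{\tau\tau}+\tfrac12I'(V)V_\tau^2+\partial_mp(V_m)=0,\qquad V_m|_{m=0}=(\gamma P_0)^{-1/\gamma}. \tag{6.1}
$$

The wall condition is now linear.

Call a quantity *flat* if it is $O(\tau^N)$ for every $N$, and *tempered* if it is $O(\tau^{-C})$ for some $C$. Put $y_j=z_*+j$.

Let $\bar V=\tau^{3\alpha}(\Phi_0+f)^3/3$ for $y\le y_3$, with $f$ from Proposition 5.3. Continue it smoothly by the self-similar solution for $y\ge y_4$. Its error in the wall condition is flat, together with all derivatives. Subtracting this error times $m\chi(y)$, we may assume that $\bar V$ satisfies the wall condition exactly.

On $0\le y\le y_3$, for small $\tau$, we have

$$
\bar V\simeq\tau^{3\alpha},\qquad |\bar V_\tau|+\tau|\bar V_{\tau\tau}|\lesssim\bar V/\tau,\qquad |\bar V_{m\tau}|\lesssim\bar V_m/\tau . \tag{6.2}
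$$

These hold uniformly in the layer. Indeed, $\mathcal D$ is a bounded combination of $\theta\partial_\theta$ and $z\partial_z$, and $\Phi_z=\Phi_0'(z)(1+O_b(\theta^\vartheta))$.

Since $z\ge\theta$, each derivative of $\bar V$ is tempered on this region, and so are $1/\bar V$ and $1/\bar V_m$. All derivatives of $\mathcal K(\bar V)$ are flat there.

**Proposition 6.1.** *For some $\tau_0>0$, (6.1) has a smooth solution $V=\bar V+\varphi$ on $\{0<\tau\le\tau_0,\ 0\le y\le y_1\}$, with all derivatives of $\varphi$ flat.*

*Proof.* Let $F_n$ be $\mathcal K(\bar V)$ multiplied by two cutoffs. The first equals $1$ for $y\le y_1$ and $0$ for $y\ge y_2$. The second is a fixed function of $n\tau$, equal to $0$ for $n\tau\le1$ and $1$ for $n\tau\ge2$. All derivatives of $F_n$ are flat, uniformly in $n$. We solve

$$
\mathcal K(\bar V+\varphi)-\mathcal K(\bar V)=-F_n,\qquad \varphi_m|_{m=0}=0,\qquad \varphi=0\ \text{ for }\tau\le1/n, \tag{6.3}
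$$

in the direction of increasing $\tau$.

By the classical one-dimensional theory [16], a smooth solution exists locally. It continues as long as its $C^2$ norm is bounded and $V,V_m$ stay in compact subsets of $(0,\infty)$ on the support of $\varphi$. Since $y_2>z_*$, the curve $m=y_2\tau^\beta$ moves faster than sound. Thus $\varphi$ is supported in $y\le y_2$.

Write $\|\varphi\|_j=\sum_{i+l\le j}\|\partial_\tau^i\partial_m^l\varphi\|_{L^2_m}$, and make the bootstrap assumption

$$
\|\varphi\|_4\le\tau^{N_0}. \tag{6.4}
$$

It bounds the derivatives of order at most three in $L^\infty$. Fix $N_0$ so large that $V\simeq\bar V$, $V_m\simeq\bar V_m$, and (6.2) holds for $V$. We prove that every $\|\varphi\|_j$ is flat, with constants independent of $n$ and of the bootstrap interval.

**Step 1: the basic estimate.** Write $I=I(V)$, so that $|I_\tau|\lesssim I/\tau$. Suppose $K>0$ with $|K_\tau|\lesssim K/\tau$. Let $\psi$ have the same support as $\varphi$ and solve

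$$
I\psi_{\tau\tau}-\partial_m(K\psi_m)=b_1\psi_\tau+b_0\psi+h,\qquad \psi_m|_{m=0}=0, \tag{6.5}
$$

where $|b_1|+\tau|b_0|\lesssim I/\tau$. Multiplying by $\psi_\tau$ shows that

$$
\mathcal E=\int_0^\infty\big[I(\psi_\tau^2+\tau^{-2}\psi^2)+K\psi_m^2\big]\,dm
$$

satisfies $\mathcal E'\le C\tau^{-1}\mathcal E+2\mathcal E^{1/2}\|I^{-1/2}h\|_{L^2}$. Hence

$$
\mathcal E(\tau)^{1/2}\le\int_0^\tau(\tau/s)^{C}\,\|I^{-1/2}h(s)\|_{L^2}\,ds .
$$

If $\|h\|_{L^2}$ is flat, so is $\mathcal E$. No spatial derivative of $K$ enters this estimate.

Equation (6.3) has the form (6.5), with

$$
\psi=\varphi,\qquad h=-F_n,\qquad K=-\int_0^1p'(\bar V_m+s\varphi_m)\,ds .
$$

The bounds on $b_0$, $b_1$ and $K_\tau$ follow from (6.2). Since $I^{-1}$ and $K^{-1}$ are tempered, $\|\varphi\|_1$ is flat.

**Step 2: higher derivatives.** Suppose that $\|\varphi\|_j$ is flat for some $j\ge1$. Differentiate (6.3) at most $j$ times. Apart from derivatives of $F_n$ and terms containing a derivative of $\varphi$ of order at least $j+1$, we obtain products of a tempered coefficient with one or more derivatives of $\varphi$ of order at most $j$.

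In each such product the orders $o_i$ satisfy $\sum(o_i-1)_+\le j+1$. Two factors of order $j$ can therefore occur only if $j\le3$. So all factors but one are bounded in $L^\infty$, by (6.4) or by $\|\varphi\|_j$, and the product has flat $L^2$ norm. Write $\equiv$ for equality up to terms with flat $L^2$ norm.

Let $\psi=\partial_\tau^j\varphi$ and $K=-p'(V_m)$. Applying $\partial_\tau^j$ to (6.3) gives

$$
I\psi_{\tau\tau}-\partial_m(K\psi_m)\equiv-(j+1)I_\tau\psi_\tau+b\,K\,\partial_\tau^{j-1}\varphi_{mm}.
$$

Here $b=jK_\tau/K$ if $j\ge2$, and $b=-p''(V_m)\bar V_{m\tau}/K$ if $j=1$. In both cases $|b|\lesssim1/\tau$.

Applying $\partial_\tau^{j-1}$ instead gives $K\partial_\tau^{j-1}\varphi_{mm}\equiv I\psi_\tau$. Thus $\psi$ satisfies (6.5) with $\|h\|_{L^2}$ flat. By Step 1, $\partial_\tau^{j+1}\varphi$ and $\partial_\tau^j\varphi_m$ have flat $L^2$ norms.

For $i+l=j-1$, (6.3) also gives

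$$
K\,\partial_\tau^i\partial_m^{l+2}\varphi\equiv I\,\partial_\tau^{i+2}\partial_m^l\varphi .
$$

Induction on $l$ controls the remaining derivatives. Hence $\|\varphi\|_{j+1}$ is flat.

**Step 3: closing the bootstrap.** In particular $\|\varphi\|_4\le C\tau^{N_0+1}$. This improves (6.4) for $\tau\le\tau_0$, with $\tau_0$ independent of $n$. The solutions therefore exist on $(0,\tau_0]$, with uniform flat bounds on all derivatives. By Arzelà–Ascoli, a subsequence converges smoothly on compact sets. The limit solves (6.1) for $y\le y_1$. ∎

## 7. Proof of Theorem 1.2

### 7.1. The region near the wall

Since $V_m>0$, Proposition 6.1 gives a smooth solution of (1.1)–(1.2) in Eulerian variables for $0\le y\le y_1$. Note that $\theta^\vartheta$ is a constant multiple of $\tau^{1-\alpha}$. Proposition 5.3 gives

$$
r=\tau^\alpha\big(\Phi_0(z)+O(\theta^\vartheta)\big),\qquad u=-\tau^{\alpha-1}\big((\mathcal D_0+\alpha)\Phi_0(z)+O(\theta^\vartheta)\big),
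$$

$$
p=\tau^{-\mu}\,\Pi_0(z)\big(1+O(\theta^\vartheta)\big).
$$

At $z=\theta$ these yield (ii). Since $w$ and $S$ are analytic through $x=0$, they also yield (iii) in this region.

### 7.2. Extension up to the collapse time

Choose $x_1>x_*$ corresponding to a value of $y$ below $y_1$. For $x\ge x_1$, put

$$
\xi=\tau r^{-\lambda}=e^{-\lambda x},\qquad s=\log r,\qquad (u,c)=r^{-k}(\hat u,\hat c),\qquad Z_\pm=\hat u\pm\ell\hat c .
$$

The Euler equations become

$$
\big(1+\lambda\xi(\hat u\pm\hat c)\big)\partial_\xi Z_\pm=(\hat u\pm\hat c)(\partial_s-k)Z_\pm\pm2\hat u\hat c . \tag{7.1}
$$

The profile is the solution $(\hat u,\hat c)=\alpha\xi^{-1}(-w,\sqrt S)$, which is independent of $s$. For it, the coefficients on the left are $v\pm\sqrt S$. By Proposition 3.1 they are positive on the closed interval $[0,\xi_1]$, where $\xi_1=e^{-\lambda x_1}$. The profile has a finite limit at $\xi=0$, where its ODE is regular. So it is smooth on $[0,\xi_1]$, with $\hat c>0$.

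Thus (7.1) is a diagonal hyperbolic system with $\xi$ as time, on a compact time interval. On $\xi=\xi_1$, the solution of Section 7.1 differs from the profile by $O(\tau^{1-\alpha})=O(e^{ks})$, together with all $s$-derivatives. Cut this difference off to $s\le s_0$. For very negative $s_0$ it is small in $C^1(\mathbb R)$.

By continuous dependence for classical solutions [16], (7.1) with these data has a smooth solution on $[0,\xi_1]\times\mathbb R$, with $\hat c>0$. By finite propagation speed and the $C^0$ estimate along characteristics, it differs from the profile by $O(e^{ks})$.

For small $\tau$, the inner and outer solutions have the same Cauchy data on the noncharacteristic curve $x=x_1$. They therefore join smoothly. We obtain a solution on all of $r\ge R(t)$ that is smooth up to $\tau=0$ for $r>0$ and satisfies (iii).

### 7.3. The far field and the energy

Choose a small $T$, and take $\tau=T$ as the initial time. Keep the data for $r\le2$, and interpolate smoothly, with positive density, to $(\rho_\infty,0)$ for $r\ge3$.

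On $r\ge1$ these data are bounded in every $C^j$, with density bounded below, uniformly as $T\to0$. Their evolution in the domain of determinacy of $\{r\ge1\}$ therefore exists for a time independent of $T$. For small $T$, it agrees with the previous solution near $r=3/2$ throughout $[0,T]$. Joining the two solutions there proves (i).

By (iii), $|u|+c\lesssim r^{-k}$ for $R(t)\le r\le1$. The energy in $\{r\le\varepsilon\}$ is therefore $O(\varepsilon^{3-k(\ell+2)})$, which proves (iv). Finally, the bounds on $k$ in Proposition 3.1 are the stated bounds on $\alpha=1/(1+k)$. ∎

## References

[1] V. A. Akinsete, J. H. S. Lee, Nonsimilar effects in the collapsing of an empty spherical cavity in water, *Phys. Fluids* 12 (1969).

[2] K. V. Brushlinskii, Ya. M. Kazhdan, On auto-models in the solution of certain problems of gas dynamics, *Russian Math. Surveys* 18 (1963).

[3] G. Cialdea, Nonlinear stability of the Guderley imploding shock wave in radial symmetry, arXiv:2610.01690.

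[4] E. A. Coddington, N. Levinson, *Theory of Ordinary Differential Equations*, McGraw-Hill, 1955.

[6] R. Hickling, M. S. Plesset, Collapse and rebound of a spherical bubble in water, *Phys. Fluids* 7 (1964).

[7] M. Holt, N. J. Schwartz, Cavitation bubble collapse in water with finite density behind the interface, *Phys. Fluids* 6 (1963).

[8] C. Hunter, On the collapse of an empty cavity in water, *J. Fluid Mech.* 8 (1960).

[9] J. Jang, J. Liu, M. Schrecker, On self-similar converging shock waves, *Arch. Ration. Mech. Anal.* (2025).

[10] H. K. Jenssen, C. Tsikkou, Non-isentropic cavity flow for the multi-d compressible Euler system, arXiv:2509.16435.

[12] J. Kim, On smooth self similar solution to compressible Euler equation with physical vacuum, arXiv:2608.30443.

[13] J. Krieger, W. Schlag, D. Tataru, Renormalization and blow up for charge one equivariant critical wave maps, *Invent. Math.* 171 (2008).

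[14] D. Krimans, S. Putterman, Power law singularity for cavity collapse in a compressible Euler fluid with Tait-Murnaghan equation of state, arXiv:2303.09025.

[15] R. B. Lazarus, Self-similar solutions for converging shocks and collapsing cavities, *SIAM J. Numer. Anal.* 18 (1981).

[16] T.-T. Li, W.-C. Yu, *Boundary Value Problems for Quasilinear Hyperbolic Systems*, Duke University, 1985.

[17] M. J. Lighthill, A technique for rendering approximate solutions to physical problems uniformly valid, *Phil. Mag.* 40 (1949).

[18] P.-L. Lions, B. Perthame, E. Tadmor, Kinetic formulation of the isentropic gas dynamics and p-systems, *Comm. Math. Phys.* 163 (1994).

[19] T. Luo, S. Yang, Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow, arXiv:2610.23605.

[20] F. Merle, Construction of solutions with exactly k blow-up points for the Schrödinger equation with critical nonlinearity, *Comm. Math. Phys.* 129 (1990).

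[21] F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid I, II, *Ann. of Math.* 196 (2022).

[22] Lord Rayleigh, On the pressure developed in a liquid during the collapse of a spherical cavity, *Phil. Mag.* 34 (1917).

[23] A. M. Shapiro, M. I. Weinstein, Radiative decay of bubble oscillations in a compressible fluid, arXiv:1004.0924.

[24] N. Tsuge, Global $L^\infty$ solutions of the compressible Euler equations with spherical symmetry, *J. Math. Kyoto Univ.* 46 (2006).

[25] L. Zou, Almost global existence and nonlinear asymptotic stability for bubble dynamics in inviscid compressible liquid, arXiv:2401.16495.
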